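\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bfH}{\mathbf H}
\newcommand{\calO}{\mathcal O}
\newcommand{\calN}{\mathcal N}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Radam}{\operatorname{Rad}_{\mathrm{am}}}
\newcommand{\normal}{\triangleleft}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\begin{document}

\title{The structure of arbitrary lattice envelopes}
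\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bader, Furman and Sauer described the compactly generated lattice envelopes of countable groups with three properties, (Irr), (CAF) and (NbC). We prove a structure theorem that needs none of these four hypotheses. Modulo the amenable radical, every lattice embedding has a standard part and a residual part. The standard part is made of lattices in semisimple Lie groups and of $S$-arithmetic lattices, with $S$ possibly infinite. The residual part lies in a totally disconnected group or covers a standard lattice, as in a construction of Burger and Mozes. Applications include a product decomposition for envelopes of finitely generated groups and the classification of the lattice envelopes of $\PSL_n(\bbQ)$. The new tool is a splitting theorem for simple $p$-adic groups that are normal in a subgroup of finite covolume.
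\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}
All locally compact groups in this paper are second countable (\textbf{lcsc}), and the totally disconnected ones are called \textbf{tdlc}. A \textbf{semisimple group} is a connected, center-free, semisimple real Lie group without compact factors, possibly trivial. A closed subgroup $E<G$ is \textbf{cofinite} if $G/E$ has a finite invariant measure. A discrete cofinite subgroup $\Gamma<G$ is a \textbf{lattice}, and $G$ is then a \textbf{lattice envelope} of $\Gamma$. Two lattice embeddings are \textbf{virtually isomorphic} if they become isomorphic after one passes to open subgroups of finite index in the envelopes and divides by compact normal subgroups. An embedding is \textbf{trivial} if it is virtually isomorphic to the identity of a discrete group.

Bader, Furman and Sauer \cite{BFS} posed the problem of describing the lattice envelopes of a given group up to virtual isomorphism. They introduced the first four of the following conditions.

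\begin{definition}
A countable group $\Gamma$ has property
\begin{itemize}
\item \textbf{(BT)} if its finite subgroups have bounded order;
\item \textbf{(Irr)} if no product of two infinite groups is virtually isomorphic to it;
\item \textbf{(CAF)} if it has no infinite amenable commensurated subgroup;
\item \textbf{(NbC)} if, in each quotient of $\Gamma$ by a finite normal subgroup, a normal subgroup $N$ that meets a commensurated subgroup $M$ trivially is centralized by a finite index subgroup of $M$;
\item \textbf{(CZ)} if it has no commensurated subgroup isomorphic to $\bbZ^n$ with $n\ge1$;
\item \textbf{(sIrr)} if no group virtually isomorphic to it has two commuting infinite normal subgroups (possibly equal).
\end{itemize}
\end{definition}

Thus (CAF) implies (CZ), and (sIrr) implies (Irr). The main result of \cite{BFS}, Theorem A there, is a trichotomy. Suppose that $\Gamma$ has (Irr), (CAF) and (NbC), and that the envelope is compactly generated. Then the embedding is virtually an irreducible lattice in a semisimple group, an $S$-arithmetic lattice up to tree extension, or a lattice in a tdlc group.

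These hypotheses exclude direct products, adelic lattices such as $\PSL_n(\bbQ)$, and the lattices obtained by lifting an $S$-arithmetic group to a covering of a graph \cite[1.8]{BM}, \cite[6.C]{CM}. Two earlier results go beyond them. The arithmeticity theorem of \cite{BFSa}, which extends work of Caprace and Monod \cite[\S5]{CM}, needs no compact generation. It concerns lattices in a product of a semisimple and a tdlc group that project densely to both factors and injectively to the first. Margolis \cite{Mgl} showed that the envelopes of a finitely generated group with (CZ) are virtually products of a semisimple and a tdlc group. In neither result is the tdlc factor of a general envelope identified.

\subsection{Main result}
Our description uses three constructions, defined precisely in \S\ref{sec:standard}.

\begin{itemize}
\item A \textbf{standard lattice} $\Lambda<L\times Q$ is a subdirect product of irreducible lattices in semisimple groups and of $S$-arithmetic lattices. Here $L$ is semisimple, and $Q$ contains as an open subgroup a restricted product $H_S$ of simple $p$-adic groups, indexed by a possibly infinite set $S$ of finite places. If $S$ is finite, then $\Lambda$ is virtually the direct product.
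\item A \textbf{building extension} enlarges $Q$ inside the automorphism group of the restricted product of the Bruhat--Tits buildings. If $S$ is finite, this is virtually a tree extension in the sense of \cite{BFS}.
\item A \textbf{cover} of $\Lambda$ is its pull-back along an extension of tdlc groups. It is \textbf{essential} if the kernel is not virtually centralized by any irreducible factor. The covers of the trivial group are the cofinite subgroups of tdlc groups, and they count as essential.
\end{itemize}

For a lattice embedding $\Gamma<G$, the quotient $G/\Radam(G)$ by the amenable radical has a canonical open subgroup $L\times D$ of finite index, with $L$ semisimple and $D$ tdlc. Intersecting it with the closure of the image of $\Gamma$ gives a cofinite subgroup of $L\times D$. We call this inclusion the \textbf{reduced pair}. If $\Gamma$ has (CAF), the reduced pair is a lattice embedding virtually isomorphic to $\Gamma<G$ (see Theorem~\ref{thm:known}). We write $\calZ$ for centralizers and $\calN$ for normalizers.

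\begin{mthm}[Structure of arbitrary lattice embeddings]\label{T:main}\hfill\\
Let $\Gamma<G$ be the reduced pair of a lattice embedding of any countable group into any lcsc group. There is a closed subgroup $G_1<G$ such that, with
\[
G_2=\calZ_G(G_1),\qquad G^\sharp=\calN_G(G_2),\qquad \Gamma_j=\Gamma\cap G_j\quad(j=1,2),
\]
the following hold.
\begin{enumerate}
\item $G^\sharp$ contains $\Gamma$ and is an intersection of open subgroups of finite index in $G$.
\item $\Gamma/\Gamma_2\to G^\sharp/G_2$ is a building extension of a standard lattice $\Lambda'<L'\times Q'$, with set of places $S'$. The quotient map sends $G_1$ isomorphically onto $L'\times H_{S'}$, and $\Gamma_1$ is a lattice in $G_1$.
\item $\Gamma_2<G_2$ is an essential cover of a standard lattice.
\item If the given envelope is compactly generated, then both standard lattices involve finitely many places, $G^\sharp$ has finite index in $G$, the group $G_1\times G_2$ is cocompact in $G$, and $\Gamma_1\times\Gamma_2$ has finite index in $\Gamma$.
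\item If the given group has (CAF) and (NbC), then $G_2$ is totally disconnected.
\end{enumerate}
\end{mthm}

In general $G^\sharp$ can have infinite index (Example~\ref{ex:swap}). The theorem does not describe the amenable radical when it is non-compact. Like the theorem of \cite{BFS}, it does not classify lattices in tdlc groups. Apart from these two ingredients it accounts for all lattice embeddings. It yields the following stronger form of the trichotomy.

\begin{mthm}[The trichotomy]\label{T:tri}\hfill\\
Let $\Gamma$ have (Irr), (CZ) and (NbC), and let $\Gamma<G$ be a lattice embedding. Assume that $\Gamma$ has (sIrr) or that $G$ is compactly generated. Then the embedding is virtually isomorphic to one of the following:
\begin{enumerate}
\item an irreducible lattice in a semisimple group;
\item a building extension of an $S$-arithmetic lattice, where $S$ is finite if $G$ is compactly generated;
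\item a lattice in a tdlc group.
\end{enumerate}
In case (3) the lattice is uniform if $\Gamma$ has (BT), and the amenable radical may be taken trivial if $\Gamma$ has (CAF).
\end{mthm}

This contains \cite[Theorem A]{BFS}. The last assumption cannot be omitted: Example~\ref{ex:fibre} is a linear group with (BT), (Irr), (CAF) and (NbC) that violates the trichotomy, even with infinite $S$ allowed. Property (CZ) cannot be weakened for finitely generated groups. Such a group with a commensurated $\bbZ^n$ is, modulo a finite normal subgroup, a lattice in a group with identity component $\bbR^n$ \cite[Theorem 5.2]{Mgl}.

\subsection{Applications}
For finitely generated groups, dropping (Irr) leads only to products. Under (BT), dropping (NbC) adds only the graph coverings mentioned above.

\begin{mthm}[Product decomposition]\label{T:product}\hfill\\
Let $\Gamma$ be finitely generated with (CAF). Every lattice embedding of $\Gamma$ is virtually isomorphic to an embedding $\Gamma'<G'$ of the following form. The group $G'$ is closed and cocompact in a product $G^{(0)}\times\dots\times G^{(m)}$. The groups $\Gamma^{(j)}=\Gamma'\cap G^{(j)}$ are lattices in $G^{(j)}$, and their product has finite index in $\Gamma'$. Moreover:
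\begin{enumerate}
\item For $j\ge1$, the embedding $\Gamma^{(j)}<G^{(j)}$ is of type (1) or (2) in Theorem~\ref{T:tri}, with $S$ finite.
\item $\Gamma^{(0)}<G^{(0)}$ is an essential cover. If $\Gamma$ has (NbC), then $G^{(0)}$ is tdlc. If $\Gamma$ has (BT), then this is a graph cover (Definition~\ref{def:cover}) of a standard lattice all of whose factors are $S$-arithmetic.
\end{enumerate}
\end{mthm}

The next result extends the Mostow rigidity theorem \cite[Theorem B]{BFS} to infinitely generated groups.

\begin{mthm}[Rigidity of adelic lattices]\label{T:adelic}\hfill\\
Let $\Lambda$ be an $S$-arithmetic lattice with $S$ infinite, for example $\PSL_n(\bbQ)$ with $n\ge2$. Every non-trivial lattice embedding of $\Lambda$ is virtually isomorphic to a building extension of the natural embedding of a finite index subgroup of $\Lambda$.
\end{mthm}

\subsection{Structure of the paper}
We collect general facts in \S\ref{sec:general}. In \S\ref{sec:standard} we define the three constructions and give the examples.

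The main new ingredient is the splitting theorem of \S\ref{sec:splitting}. Suppose that a simple $p$-adic group $H$ is normal in a cofinite subgroup of a group $D$ with trivial amenable radical. We show that the action of $H$ on its building extends to a finite index subgroup of $D$, whatever the centralizer of $H$ may be. When $H$ itself is cofinite this is \cite[Theorem 5.11]{BFS}. We reduce to that case by splitting the Furstenberg boundary of $D$. Boundaries were applied to lattice envelopes in \cite{F2,LB}. Our combination of recurrence and contraction is in the spirit of the factor theorems of Margulis \cite{Mar} and Bader--Shalom \cite{BS}, and the passage to limits of projective maps is Furstenberg's.

Theorem~\ref{T:main} is proved in \S\ref{sec:proof}. The reduction to a product and the use of (NbC) follow \cite{BFS}, and the arithmeticity of the projection to the Lie factor comes from \cite{CM,BFSa}. The remaining theorems are proved in \S\ref{sec:applications}. Statements in \cite{BFS,BFSa,Mgl} are numbered as in the arXiv versions.

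\section{Cofinite subgroups, boundaries, and completions}\label{sec:general}

\subsection{Cofinite subgroups}
We use the following standard facts freely; see \cite[Chapter I]{Rag} and \cite[\S\S3.2--3.3]{BFS}.

\begin{lemma}\label{lem:cofinite}
Let $E<G$ be cofinite.
\begin{enumerate}
\item If $E<F<G$ with $F$ closed, both inclusions are cofinite. If $F$ is open, it has finite index.
\item If $O<G$ is open, then $E\cap O$ is cofinite in $O$.
\item If $J\normal G$ is closed and $EJ$ is closed, then $E\cap J$ is cofinite in $J$, and $EJ/J$ is cofinite in $G/J$.
\item If $E$ is compact, so is $G$.
\end{enumerate}
\end{lemma}

We also need a criterion for lattices. Let $L$ be semisimple, let $Q$ be tdlc, let $V<Q$ be compact open, and let $\Lambda<L\times Q$ project densely to $Q$. Then $L\times Q=\Lambda\cdot(L\times V)$, and therefore
\begin{equation}\label{eq:criterion}
\text{$\Lambda$ is a lattice if $\Lambda\cap(L\times V)$ projects injectively onto a lattice in $L$.}
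\end{equation}

\begin{theorem}\label{thm:known}\hfill
\begin{enumerate}
\item \cite[Theorem 3.3.3]{BMo} If $\Radam(G)=1$, then $L=G^0$ is semisimple, $D=\calZ_G(L)$ is tdlc with $\Radam(D)=1$, and $L\times D$ is open and of finite index in $G$.
\item \cite[Theorem 9.5]{BrG}, see also \cite[proof of Theorem 5.2]{BFS}. Let $O\to L$ be a continuous epimorphism onto a semisimple group with amenable kernel $R$. If $\Gamma<O$ is a lattice, then its image is a lattice in $L$, and $\Gamma\cap R$ is a lattice in $R$.
\item \cite[Theorem 5.2]{BFS} Lattice envelopes of groups with (CAF) have compact amenable radical.
\end{enumerate}
\end{theorem}

\subsection{Boundaries}
A \emph{boundary} of $D$ is a minimal and strongly proximal compact $D$-space. The Furstenberg boundary $\partial D$ maps equivariantly onto every boundary \cite{F1}. The kernel of the action on $\partial D$ is $\Radam(D)$ \cite{Fur}. If $E<D$ is cofinite, then every $D$-boundary is an $E$-boundary \cite{F2}, \cite[\S3.4]{BFS}. Hence triviality of the amenable radical passes to cofinite subgroups. It also passes to closed normal subgroups, since the radical is characteristic.

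\begin{lemma}\label{lem:aut}
Let $\Radam(D)=1$, and let $E<D$ be cofinite. A topological automorphism $\alpha$ of $D$ that fixes $E$ pointwise is the identity.
\end{lemma}

\begin{proof}
Twisting the action on $\partial D$ by $\alpha$ gives a boundary. So there is a continuous map $f\colon\partial D\to\partial D$ with $f(gb)=\alpha(g)f(b)$. This map commutes with $E$. It has a fixed point by proximality, and so it is the identity by minimality. Thus $g$ and $\alpha(g)$ act alike on $\partial D$, and this action is faithful.
\end{proof}

\subsection{Completions}
The next lemma is well known; compare \cite[\S4.2]{BFS}.

\begin{lemma}\label{lem:completion}
Let $f_j\colon\Lambda\to Q_j$, $j=1,2$, be homomorphisms with dense image into tdlc groups. Assume that the preimages of compact open subgroups under $f_1$ and under $f_2$ are commensurable, and that $Q_2$ has no non-trivial compact normal subgroup. Then $f_2=\pi f_1$ for a continuous epimorphism $\pi\colon Q_1\to Q_2$ with compact kernel.
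\end{lemma}

\begin{proof}
Let $W$ be the closure of the image of $\Lambda$ in $Q_1\times Q_2$. If $V<Q_1$ is compact open, then $W\cap(V\times Q_2)$ is the closure of the image of $f_1^{-1}(V)$, which is compact. So $W\to Q_1$ is proper and onto, and likewise $W\to Q_2$. The kernel of $W\to Q_1$ is a compact normal subgroup of $Q_2$, hence trivial. So $W$ is the graph of $\pi$.
\end{proof}

\section{Standard lattices, building extensions, and covers}\label{sec:standard}

\subsection{Simple $p$-adic groups and their buildings}
A \emph{simple $p$-adic group} is a group $H=\bfH(k)^+$. Here $k$ is a finite extension of $\bbQ_p$, the $k$-group $\bfH$ is connected, adjoint, absolutely simple and isotropic, and $\bfH(k)^+$ is the subgroup generated by the unipotent elements. Let $X$ be its Bruhat--Tits building. The first three facts below are classical \cite[Chapter I]{Mar}, \cite{BT,Tits}, and the last one is \cite[Theorem 5.1]{BaG}.

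\begin{itemize}
\item[(H1)] $H$ is non-discrete and abstractly simple, and has finitely many topological outer automorphisms.
\item[(H2)] $H$ acts on $X$ properly, cocompactly and preserving types. The fixed point set of the stabilizer of a simplex is the closed simplex. No proper non-empty closed convex subset of $X$ is $H$-invariant.
\item[(H3)] A minimal parabolic subgroup $P<H$ is amenable and cocompact. There are finitely many subgroups $P'$ containing $P$, and they are closed and self-normalizing. Each $F=H/P'$ embeds equivariantly in the projective space of a finite-dimensional representation over $k$. For every $\xi\in F$ there are $a\in H$ and a dense set $\Omega\subset F$ (a big cell) with $a^n\eta\to\xi$ for all $\eta\in\Omega$.
\item[(H4)] Continuous homomorphisms from $H$ to lcsc groups have closed image.
\end{itemize}

\begin{theorem}[{\cite[Theorem 5.11]{BFS}}]\label{thm:BFS}
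If $H$ is cofinite in an lcsc group $A$, then its action on $X$ extends to a continuous homomorphism $A\to\Aut(X)$ with compact kernel.
\end{theorem}

This homomorphism is proper, because a vertex stabilizer in $A$ is open and has a compact cofinite subgroup.

\begin{lemma}\label{lem:building}\hfill
\begin{enumerate}
\item The centralizer of $H$ in $\Aut(X)$ is trivial.
\item A non-trivial closed subgroup $J<\Aut(X)$ normalized by $H$ contains $H$.
\item Let $H'$ be another simple $p'$-adic group with building $X'$. Let $H\le A\le\Aut(X)$ and $H'\le A'\le\Aut(X')$ be closed subgroups. Every topological isomorphism $A\to A'$ is induced by a unique isomorphism $X\to X'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The centralizer preserves the fixed point set of each vertex stabilizer.

(2) Otherwise $J\cap H=1$ by simplicity. By (H4), applied to $H\to\calN(J)/J$, the group $JH$ is closed. So $J\cong JH/H$ is compact. Its fixed point set is non-empty, convex and $H$-invariant, and hence $J=1$.

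(3) Identify $A$ with $A'$, and let $A^+$ be the normal subgroup of finite index that preserves types in both buildings. It contains $H$ and $H'$. By (H2) and the Bruhat--Tits fixed point theorem, $x\mapsto A^+_x$ is a bijection from the vertices of $X$ to the maximal compact subgroups of $A^+$. Two vertices $x\neq y$ are adjacent if and only if $A^+_x\cap A^+_y$ fixes no third vertex. One direction is (H2), and for the other one considers the simplices met by the geodesic $[x,y]$. Since $X$ is a flag complex, it is determined by $A^+$, and $X'$ has the same description. Uniqueness follows from (1).
\end{proof}

\begin{setup}\label{setup}
Let $(H_\nu)_{\nu\in S}$ be a family of simple $p$-adic groups in which each prime $p$ occurs finitely often. Choose a vertex $o_\nu$ in the building $X_\nu$, and let $U_\nu<H_\nu$ be its stabilizer. Let $H_S$ be the restricted product of the $H_\nu$ with respect to the $U_\nu$. Let $X_S$ be the restricted product of the $X_\nu$ with respect to $o=(o_\nu)$.

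The group $\Aut(X_S)$ consists of the maps given by a permutation $\sigma$ of $S$ and isomorphisms $X_\nu\to X_{\sigma(\nu)}$, almost all of which preserve the base vertices. A building $X_\nu$ determines $p$, so the stabilizer of $o$ is a product of compact groups. Declaring it open makes $\Aut(X_S)$ a tdlc group, and $H_S$ is a closed subgroup.
\end{setup}

\subsection{Standard lattices}
Let $K$ be a number field with ring of integers $\calO$, and let $\bfH$ be a connected, adjoint, absolutely simple $K$-group. Let $L$ be the product of the groups $\bfH(K_\nu)^0$ over the isotropic infinite places, and assume $L\neq1$. Let $\Lambda<\bfH(K)\cap L$ contain a finite index subgroup of $\bfH(\calO)$. Let $S$ be the set of finite places at which $\Lambda$ is unbounded, and assume $S\ne\emptyset$. Let $Q$ be the closure of $\Lambda$ in the restricted product of the $\bfH(K_\nu)$, $\nu\in S$. We call $\Lambda<L\times Q$ an \emph{$S$-arithmetic lattice}.

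We use Setup~\ref{setup} with $H_\nu=\bfH(K_\nu)^+$, where $o_\nu$ is the vertex fixed by $\bfH(\calO_\nu)$ for almost all $\nu$. Then $Q$ is a closed subgroup of $\Aut(X_S)$. The following theorem rests on Margulis' commensurator criterion and strong approximation.

\begin{theorem}[{\cite[Lemma 3.4, Theorems 3.6 and 3.7]{BFSa}}]\label{thm:arith}\hfill
\begin{enumerate}
\item If $\Lambda$ is $S$-arithmetic, then $H_S$ is open in $Q$, and a finite index subgroup of $\Lambda$ lies in $\bfH(\calO[S])$. In particular, the preimages in $\Lambda$ of compact open subgroups of $Q$ are commensurable with $\bfH(\calO)$.
\item Let $\Delta$ be an irreducible lattice in a semisimple group $L$. If $\Lambda<L$ commensurates $\Delta$ and contains it with infinite index, then $\Lambda$ is $S$-arithmetic, and $\Delta$ is commensurable with $\bfH(\calO)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:standard}
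For $1\le i\le n$, where $n\ge0$, let $\Lambda_i<L_i\times Q_i$ be either an $S_i$-arithmetic lattice or an irreducible lattice in a non-trivial semisimple group $L_i$. In the second case $Q_i=1$ and $S_i=\emptyset$. Let $\Delta_i<\Lambda_i$ be the preimage of a compact open subgroup of $Q_i$.

Let $\Lambda<\prod\Lambda_i$ map onto each $\Lambda_i$ and contain a finite index subgroup of each $\Delta_i$. Put $L=\prod L_i$ and $S=\bigsqcup S_i$, and let $Q$ be the closure of $\Lambda$ in $\prod Q_i$. We call $\Lambda<L\times Q$ a \emph{standard lattice} with \emph{factors} $L_i$. A \emph{building extension} of it is an embedding $\Lambda<L\times Q^*$, where $Q^*<\Aut(X_S)$ is closed and contains $Q$ as a cofinite subgroup.
\end{definition}

The group $Q$ is open in $\prod Q_i$. Preimages in $\Lambda$ of compact open subgroups of $Q$ are commensurable with $\prod\Delta_i$. So $\Lambda$ is indeed a lattice, by \eqref{eq:criterion}. For the comparison with tree extensions when $S$ is finite, see \cite[Remark 4.5]{BFS}.

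\begin{lemma}\label{lem:standard}
Let $\Lambda<L\times Q$ be a standard lattice.
\begin{enumerate}
\item If a closed subgroup $O<\prod Q_j$ is normalized by $\Lambda$ and $O\cap Q_i$ is open in $Q_i$, then $O\supset H_{S_i}$. In particular $Q\supset H_S$, and $Q$ has no non-trivial compact normal subgroup.
\item If $S$ is finite, then $\Lambda$ is finitely presented and has finite index in $\prod\Lambda_i$. Moreover, a normal subgroup of $\Lambda$ that contains a finite index subgroup of each $\Delta_i$ has finite index.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $\nu\in S_i$ the group $O\cap H_\nu$ is non-trivial and closed. It is normalized by $\Lambda_i$, hence by $Q_i\supset H_\nu$, so it equals $H_\nu$. The groups $H_\nu$ topologically generate $H_{S_i}$. A compact normal subgroup of $Q$ meets each $H_\nu$ trivially, so it centralizes $H_S$ and is trivial.

(2) Now $H_S$ has finite index in $\prod Q_i$. By (1) and \eqref{eq:criterion}, both $\Lambda$ and the normal subgroups in question are lattices in $L\times\prod Q_i$. So they have finite index in $\prod\Lambda_i$. The groups $\Lambda_i$ are finitely presented; see \cite[Chapter IX]{Mar} and \cite{BoS}.
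\end{proof}

\subsection{Covers}

\begin{definition}\label{def:cover}
Let $\Lambda<L\times Q$ be a standard lattice. Let $\hat Q\to Q$ be an epimorphism of tdlc groups with compact kernel, and let $\Lambda\to\hat Q$ be a lift with dense image. Thus $\Lambda$ is a lattice in $L\times\hat Q$. Let
\[
1\to N\to E\to\hat Q\to1
\]
be an extension of tdlc groups, and let $E$ be cofinite in a tdlc group $D$. The preimage $\Gamma<L\times E$ of $\Lambda$ is cofinite in $L\times D$, and it is a lattice if and only if $N$ is discrete. We call $\Gamma<L\times D$ a \emph{cover} of $\Lambda$.

The factor $L_i$ is \emph{split} if $\calZ_\Gamma(N)\cap(L_i\times U)$ projects onto a lattice in $L_i$, for one (equivalently, every) compact open $U<D$. The cover is \emph{essential} if no factor is split.

It is a \emph{graph cover} if $D$ is closed in the automorphism group of a connected locally finite graph $Y$, the group $\Gamma$ acts cocompactly on $Y$, and $N$ acts freely on the vertices. Then $\Gamma$ consists of the lifts to $Y$ of an action of $\Lambda$ on $N\backslash Y$.
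\end{definition}

The examples of \cite[1.8]{BM} and \cite[\S2.4]{BFS} are graph covers in which $Y$ is a tree.

\subsection{Two examples}
In both examples $\Lambda=\PGL_2(\bbQ)\cap\PSL_2(\bbR)$. This is an $S$-arithmetic lattice in $\PSL_2(\bbR)\times Q$, where $S$ is the set of all primes.

\begin{example}\label{ex:fibre}
The parities of the valuations of the determinant define a continuous homomorphism $\delta\colon Q\to\bigoplus_p\bbZ/2$. Its restriction to $\Lambda$ is onto, with kernel $\PSL_2(\bbQ)$. Regard $\Lambda$ as a discrete group, and put
\[
G=\PSL_2(\bbR)\times\{(x,\lambda)\in Q\times\Lambda:\delta(x)=\delta(\lambda)\},\qquad\Gamma=G\cap(\Lambda\times\Lambda).
\]
Since $G$ is open in $\PSL_2(\bbR)\times Q\times\Lambda$, the group $\Gamma$ is a lattice in $G$. It is linear over $\bbQ$ with trivial amenable radical. So it has (BT), and it has (CAF) and (NbC) by \cite[Theorem 1.4]{BFS}.

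We check (Irr). The group $\Gamma$ contains two copies $\Sigma_1,\Sigma_2$ of the simple group $\PSL_2(\bbQ)$, and each is the centralizer of the other. They lie in every finite index subgroup $\Gamma'$, and every non-trivial normal subgroup of $\Gamma'$ contains one of them. So two commuting non-trivial normal subgroups of $\Gamma'$ must be $\Sigma_1$ and $\Sigma_2$. But $\Sigma_1\Sigma_2$ has infinite index.

The group $G^0$ is non-compact and centralizes the infinite subgroup $\Sigma_2$ of the lattice. This does not happen, even virtually, in any case of Theorem~\ref{T:tri}.
\end{example}

\begin{example}\label{ex:swap}
Here $X_S$ is the restricted product of the $(p+1)$-regular trees. The group $\Lambda$ is transitive on its vertices, and $N=\bigoplus_p(\bbZ/2)^{*(p+1)}$ acts simply transitively on them. So $\Lambda\times N$ is a lattice in $G=\PSL_2(\bbR)\times\Aut(X_S\times X_S)$. The two trees at each prime can be exchanged independently. The group $G^\sharp$ of Theorem~\ref{T:main} consists of the elements that exchange none of them, and $G/G^\sharp\cong\prod_p\bbZ/2$.
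\end{example}

\section{The splitting theorem}\label{sec:splitting}

\subsection{One place}

\begin{theorem}[Splitting theorem]\label{thm:split}
Let $D$ be an lcsc group with $\Radam(D)=1$, and let $E<D$ be cofinite. Let $H\normal E$ be a closed normal subgroup that is a simple $p$-adic group, and put $Z=\calZ_D(H)$. Then $\calN_D(Z)$ is open and of finite index in $D$. The action of $H$ on its building $X$ extends to a continuous homomorphism $\calN_D(Z)\to\Aut(X)$ with kernel $Z$ and closed image.
\end{theorem}

\begin{proof}
Put $Z_E=Z\cap E$. By (H1) the $\sigma$-compact subgroup $HZ_E$ has finite index in $E$, so it is open. We may thus assume $E=H\times Z_E$. The space $B=\partial D$ is a faithful $D$-boundary and an $E$-boundary.

\smallskip\noindent\emph{The boundary is a product.}
Let $\mathcal C$ be the set of probability measures on $B$ that are fixed by the minimal parabolic subgroup $P$. It is non-empty, compact and $Z_E$-invariant. As $H/P$ is compact, $H\mathcal C$ is compact and $E$-invariant, so it contains a Dirac measure. Hence $P$ has a fixed point in $B$.

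Let $P'\supset P$ be maximal among the subgroups of $H$ whose fixed point set $B'$ is non-empty. Then $HB'$ is compact and $E$-invariant, so $HB'=B$. Every point of $B'$ has stabilizer exactly $P'$ in $H$, and $P'$ is self-normalizing. So, with $F=H/P'$, the map
\[
F\times B'\to B,\qquad (hP',b)\mapsto hb,
\]
is a homeomorphism, which we use as an identification. The group $H$ acts on the first coordinate only, and $Z$ on the second only. The action of $H$ on $F$ is faithful. Let $\phi\colon B\to F$ be the projection.

\smallskip\noindent\emph{Small elements of $D$ map fibres of $\phi$ into fibres.}
Embed $F$ in a projective space $\mathbb P(W)$ as in (H3), and assume that $F$ spans $W$. Choose lines $\xi_1,\dots,\xi_m\in F$ that form a basis. Choose open sets $O_j\ni\xi_j$ in $F$ such that all lines $\zeta_1\in O_1,\dots,\zeta_m\in O_m$ form a basis. By compactness of $B'$, the set
\[
\mathcal U=\{g\in D:\ \phi(g(\xi_j,b))\in O_j\text{ for all $j$ and all $b\in B'$}\}
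\]
is an open neighborhood of the identity. We claim that for all $g\in\mathcal U$ and $\xi\in F$,
\begin{equation}\label{eq:constant}
\text{the map $B'\to F$, $b\mapsto\phi(g(\xi,b))$, is constant.}
\end{equation}

Fix $\xi$, and choose $a\in H$ and $\Omega\subset F$ as in (H3). The element $a$ preserves a finite measure of full support on $D/E$. By Poincar\'e recurrence, the elements $g$ for which $g^{-1}E$ is recurrent under $a$ are dense in $D$. Condition \eqref{eq:constant} is closed in $g$, so it suffices to prove it for such $g\in\mathcal U$.

There are $n_l\to\infty$, elements $\varepsilon_l\to1$ in $D$, and $e_l=(h_l,z_l)\in H\times Z_E$, with $a^{n_l}g^{-1}=\varepsilon_lg^{-1}e_l$. Equivalently,
\[
e_l\,g=g\,\varepsilon_l^{-1}a^{n_l}.
\]
Apply both sides to a point $(\eta,b)\in\Omega\times B'$, and then apply $\phi$. This gives
\begin{equation}\label{eq:limit}
h_l\cdot\phi(g(\eta,b))\longrightarrow\phi(g(\xi,b)).
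\end{equation}
After passing to a subsequence, there are scalars $c_l\in k^\times$ such that $c_lh_l$ converges to a non-zero endomorphism $T$ of $W$. By \eqref{eq:limit}, $T$ maps each line $\phi(g(\eta,b))$, $\eta\in\Omega$, into the line $\phi(g(\xi,b))$. For fixed $b$ the former lines span $W$, because $g\in\mathcal U$ and $\Omega$ is dense. Hence
\[
\phi(g(\xi,b))=T(W)\qquad\text{for every }b\in B'.
\]
The right hand side does not depend on $b$. This proves \eqref{eq:constant}.

\smallskip\noindent\emph{The kernel of the action on $F$.}
Let $D_1$ be the group of all elements of $D$ that permute the fibres of $\phi$. It contains $\mathcal U\cap\mathcal U^{-1}$ and $E$, so it is open and of finite index. It acts continuously on $F$. Let $J$ be the kernel of this action. Then $Z\subset J$ and $H\cap J=1$.

By (H4) the group $EJ=HJ$ is closed. By Lemma~\ref{lem:cofinite}(3), $Z_E=E\cap J$ is cofinite in $J$, and $H$ is cofinite in $D_1/J$. Now $\Radam(J)=1$, and conjugation by an element of $H$ is an automorphism of $J$ that fixes $Z_E$ pointwise. By Lemma~\ref{lem:aut}, $H$ centralizes $J$. So $J=Z$.

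In particular $D_1\subset\calN_D(Z)$. The group $Z$ acts minimally on $B'$, since $E$ acts minimally on $B$. So the fibres of $\phi$ are exactly the minimal closed $Z$-invariant sets, and $\calN_D(Z)=D_1$.

Finally, $D_1/Z$ acts faithfully on the boundary $F$, so it has no non-trivial compact normal subgroup. Theorem~\ref{thm:BFS} embeds it as a closed subgroup of $\Aut(X)$.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
Let $H,H'<D$ be two subgroups as in Theorem~\ref{thm:split}, possibly for different cofinite subgroups. Let $Z,Z'$ be their centralizers in $D$. If $H$ and $H'$ do not commute, then $Z=Z'$.
\end{lemma}

\begin{proof}
The infinite simple groups $H$ and $H'$ lie in the finite index subgroups $\calN_D(Z)$ and $\calN_D(Z')$. Let $\rho\colon\calN_D(Z)\to\Aut(X)$ be the homomorphism for $H$. Let $J$ be the closure of $\rho(Z'\cap\calN_D(Z))$. It is normalized by $H$ and centralized by $\rho(H')$.

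If $J\neq1$, then $J\supset H$ and hence $\rho(H')=1$, by Lemma~\ref{lem:building}. This means that $H'\subset Z$, which is excluded. So $J=1$, that is, $H$ centralizes the finite index subgroup $Z'\cap\calN_D(Z)$ of $Z'$. As $H$ normalizes $Z'$, Lemma~\ref{lem:aut} gives $Z'\subset Z$. The other inclusion follows by symmetry.
\end{proof}

\subsection{Many places}

\begin{theorem}\label{thm:many}
Let $D$ be tdlc with $\Radam(D)=1$, and let $E<D$ be cofinite. Let $H_S<E$ be a closed subgroup as in Setup~\ref{setup}, with every $H_\nu$ normal in $E$. Put $Z=\calZ_D(H_S)$ and $D^\sharp=\calN_D(Z)$.

Then $D^\sharp$ is an intersection of open subgroups of finite index, and it has finite index if $S$ is finite. The action of $H_S$ on $X_S$ extends to a continuous homomorphism $\rho\colon D^\sharp\to\Aut(X_S)$ with kernel $Z$.
\end{theorem}

\begin{proof}
The groups $Z_\nu=\calZ_D(H_\nu)$ are pairwise distinct, and their intersection is $Z$. Let $g\in D^\sharp$. Then $gH_\nu g^{-1}$ is non-abelian and centralizes $Z$, so it is not contained in $Z$. Hence it fails to commute with some $H_\mu$, and $gZ_\nu g^{-1}=Z_\mu$ by Lemma~\ref{lem:dichotomy}. So $D^\sharp$ is the stabilizer of the set $\{Z_\nu:\nu\in S\}$. Each $Z_\nu$ has an open normalizer of finite index by Theorem~\ref{thm:split}. The claims about the index follow by treating one conjugacy class at a time.

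If $gZ_\nu g^{-1}=Z_\mu$, then $g$ induces an isomorphism $\calN_D(Z_\nu)/Z_\nu\to\calN_D(Z_\mu)/Z_\mu$. By Lemma~\ref{lem:building}(3) it induces a unique isomorphism $X_\nu\to X_\mu$. This defines an action of $D^\sharp$ on $\prod_\nu X_\nu$ with kernel $Z$, which extends the action of $H_S$.

Each $D^\sharp$-orbit $I\subset S$ is finite. The action on $X_I=\prod_{\nu\in I}X_\nu$ is continuous, and isometric for a suitable CAT(0) product metric. Let $U<D^\sharp$ be compact open. It has a fixed point in each $X_I$, and it contains $U_\nu$ for almost all $\nu$. By (H2), the base point $o_I$ is therefore the unique fixed point of $U$ in $X_I$, for almost all $I$. The same holds for $gUg^{-1}$. Hence every $g\in D^\sharp$ fixes $o_I$ for almost all $I$, and so defines an element of $\Aut(X_S)$. The stabilizer of $o$ contains an open subgroup of $U$ and acts continuously on each $X_I$. So $\rho$ is continuous.
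\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{sec:proof}

\subsection*{Step 1. The reduced pair}
Let $\Gamma<G=L\times D$ be the reduced pair, and let $U<D$ be compact open. Apply Theorem~\ref{thm:known}(2) to the preimage of $L\times U$ in the given envelope. It shows that the part of the image of the given lattice that lies in $L\times U$ projects onto a lattice $\Delta<L$. As $L\times U$ is open and $\Delta\times U$ is closed, taking the closure does not change this projection. So we have:
\begin{itemize}
\item[(R)] $\Gamma$ is cofinite in $L\times D$, the radical $\Radam(D)$ is trivial, and $\Gamma\cap(L\times U)$ projects onto a lattice $\Delta<L$.
\end{itemize}
In particular, $N=\Gamma\cap D$ is open in $\Gamma$. Only (R) is used in Step 2.

\subsection*{Step 2. The pair is a cover of a standard lattice}
The projection $\Lambda\cong\Gamma/N$ of $\Gamma$ to $L$ commensurates $\Delta$, because $D$ commensurates $U$. Write $L=L_1\times\dots\times L_n$ so that each $\Delta_i=\Delta\cap L_i$ is an irreducible lattice in $L_i$ \cite[Theorem 5.22]{Rag}. The projection $\Lambda_i$ of $\Lambda$ to $L_i$ contains and commensurates $\Delta_i$. If the index is finite, then $\Lambda_i$ is an irreducible lattice. Otherwise it is $S_i$-arithmetic, by Theorem~\ref{thm:arith}. So $\Lambda$ is a standard lattice in $L\times Q$, with $Q$ and $S$ as in Definition~\ref{def:standard}.

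Let $E$ be the closure of the projection of $\Gamma$ to $D$. It is cofinite in $D$ and normalizes $N$. Put $\hat Q=E/N$. The map $\Lambda\to\hat Q$ has dense image, and the preimage of the compact open subgroup $(U\cap E)N/N$ is $\Delta$. By Lemmas~\ref{lem:completion} and \ref{lem:standard}, there is an epimorphism $\hat Q\to Q$ with compact kernel that is compatible with $\Lambda$. By construction $\Gamma$ is the preimage of $\Lambda$ in $L\times E$. So $\Gamma<L\times D$ is a cover of $\Lambda$. Let $\pi\colon E\to Q$ be the composite map.

\subsection*{Step 3. Lifting the split factors}
The groups $\Gamma$ and $E$ have trivial amenable radical. So $N$ has trivial center, and $C=\calZ_\Gamma(N)$ projects injectively to $\Lambda$.

Let $L_i$ be a split factor. The group $C_i=C\cap(L_i\times D)$ is normal in $\Gamma$. The closure $E_i$ of its projection to $D$ is normal in $E$, and $\pi(E_i)\subset Q_i$. By the definition of a split factor, $M_i=C_i\cap(L_i\times U)$ projects isomorphically onto a finite index subgroup of $\Delta_i$. So $C_i$ is a lattice in $L_i\times E_i$, by \eqref{eq:criterion}.

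Let $V<Q$ be compact open. The preimage of $V$ in $C_i$ is commensurable with $M_i$, so its projection to $D$ is relatively compact. This projection is dense in $E_i\cap\pi^{-1}(V)$. Hence $\pi|_{E_i}$ is proper. Its kernel is a compact normal subgroup of $E$, and so it is trivial. The image $\pi(E_i)$ is closed and contains a finite index subgroup of $\Delta_i$, so it is open in $Q_i$. It contains $H_{S_i}$ by Lemma~\ref{lem:standard}(1). Let $E_i^+$ be the preimage of $H_{S_i}$ in $E_i$. It is open in $E_i$.

Let $L'$ be the product of the split factors, and let $L''$ be the product of the others. Let $S'$ be the union of the $S_i$ over the split factors. For $i\ne j$ we have $[C_i,C_j]\subset C\cap N=1$. So the $E_i^+$ commute, and their product is the image of a continuous section of $\pi$ over $H_{S'}$. It is therefore closed, and we identify it with $H_{S'}$. It centralizes $N$. Each $H_\nu$, $\nu\in S'$, is normal in $E$, and $E$ acts on it through $\pi$. We define
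\[
G_1=L'\times H_{S'}.
\]
The group $\Gamma_1=\Gamma\cap G_1$ is discrete, since it meets the open subgroup $N$ of $\Gamma$ trivially. It contains the product of the lattices $C_i\cap(L_i\times E_i^+)$. So it is a lattice in $G_1$.

\subsection*{Step 4. The standard quotient}
Apply Theorem~\ref{thm:many} to $H_{S'}<E<D$. It gives $Z$, $D^\sharp\supset E$ and $\rho\colon D^\sharp\to\Aut(X_{S'})$. We have
\[
G_2=L''\times Z,\qquad G^\sharp=L\times D^\sharp,
\]
which proves (1).

Let $\Lambda'$ be the projection of $\Lambda$ to $L'$, and let $Q'$ be the projection of $Q$ to the product of the corresponding $Q_i$. Then $\Lambda'<L'\times Q'$ is a standard lattice. The maps $\rho|_E$ and $E\to Q\to Q'$ induce the same conjugation action on each $H_\nu$. So they agree, by Lemma~\ref{lem:building}(1). Hence the continuous injection
\[
G^\sharp/G_2=L'\times D^\sharp/Z\longrightarrow L'\times\Aut(X_{S'})
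\]
sends the image of $\Gamma$ onto the discrete group $\Lambda'$. So that image is discrete. By Lemma~\ref{lem:cofinite}(3) it is a lattice in $G^\sharp/G_2$, and $\Gamma_2$ is cofinite in $G_2$.

Let $V<D^\sharp/Z$ be the stabilizer of $o$, an open subgroup. The lattice $\Lambda'\cap(L'\times V)$ of $L'\times V$ projects injectively onto a discrete subgroup of $L'$. By Lemma~\ref{lem:cofinite}(3) and (4), $V$ is compact. So $\rho$ identifies $D^\sharp/Z$ with a closed subgroup $Q^*<\Aut(X_{S'})$. The subgroup $Q'<Q^*$ is cofinite, because $L'\times Q'$ contains the lattice $\Lambda'$. This proves (2).

\subsection*{Step 5. The residual part}
The group $Z$ is normal in the cofinite subgroup $D^\sharp$, so $\Radam(Z)=1$. The group $\Gamma_2\cap(L''\times(U\cap Z))$ is cofinite in $L''\times(U\cap Z)$ and projects into $\Delta\cap L''$. So its projection is a lattice of finite index in $\Delta\cap L''$. Thus $\Gamma_2<L''\times Z$ satisfies (R). By Step 2 it is a cover of a standard lattice, whose factors are the non-split $L_i$ and whose places lie in $S$. Since $N\subset Z$, the kernel of this cover is $\Gamma_2\cap Z=N$. As $\calZ_{\Gamma_2}(N)\subset C$, the cover is essential. This proves (3).

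\subsection*{Step 6. The additional hypotheses}
Suppose that the given envelope, and hence $D$, is compactly generated. Then $D$ acts transitively on a connected graph of finite degree $d$ with vertex stabilizer $U$, a Cayley--Abels graph. The action is faithful, since its kernel is compact and normal. So the orders of the finite continuous quotients of $U$ involve only primes $\le d$. The same then holds for closed subgroups of $\pi(U\cap E)$. But $\pi(U\cap E)$ is open in $Q$. So it contains $U_\nu$, and with it an infinite pro-$p$ group, for almost all $\nu\in S$, where $p$ is the residue characteristic of $\nu$. Hence $S$ is finite.

It follows that $G^\sharp$ has finite index, and that $H_{S'}$ is cocompact in $Q^*$. So $G_1\times G_2$ is closed and cocompact in $G$. The group $\Gamma_1\times\Gamma_2$ is cofinite in $G$. It is open in $\Gamma$, as it contains $N$, so it has finite index in $\Gamma$. This proves (4).

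Finally, suppose that the given group has (CAF) and (NbC). Its image $\bar\Gamma$ modulo the amenable radical of the envelope is discrete, and it is a quotient by a finite normal subgroup. Both $L$ and $D$ are normalized by $\bar\Gamma$. So $N$ is normal in $\bar\Gamma$, and $M=\Gamma\cap(L\times U)$ is commensurated by $\bar\Gamma$. For small $U$ we have $M\cap N=1$. By (NbC), a finite index subgroup of $M$ centralizes $N$. So every factor is split, and $G_2=Z$. This proves (5). \qed

\section{Proofs of Theorems~\ref{T:tri}--\ref{T:adelic}}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{T:tri}]
We first show that $R=\Radam(G^0)$ is compact. For finitely generated $\Gamma$ this is due to Margolis \cite{Mgl}. The group $L=G^0/R$ is semisimple, and $\Out(L)$ is finite. So $G/R$ has an open subgroup $L\times\tilde D$ of finite index, where $\tilde D=\calZ_{G/R}(L)$ is tdlc and normal. Let $U<\tilde D$ be compact open. Let $R_U$ and $O$ be the preimages in $G$ of $U$ and of $L\times U$.

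By Theorem~\ref{thm:known}(2), $A=\Gamma\cap R_U$ is a lattice in the amenable group $R_U$. It is commensurated in $\Gamma$. It is also a discrete amenable subgroup of the almost connected group $O$. So it is virtually polycyclic, by the Gleason--Yamabe theorem and the Tits alternative (cf.\ \cite[\S2]{Mil}).

Suppose that $A$ is infinite. Take a torsion-free polycyclic subgroup of finite index, and consider the center of its Fitting subgroup. This center is isomorphic to $\bbZ^r$ with $r\ge1$, and its commensurability class depends only on that of $A$. So it is commensurated in $\Gamma$, contrary to (CZ). Hence $A$ is finite and $R$ is compact. The hypotheses pass to quotients by finite normal subgroups, so we may assume $R=1$.

If $L=1$, we are in case (3). The two supplements then follow from \cite[Lemma 3.9]{BFS} and Theorem~\ref{thm:known}(3). Assume now $L\ne1$, and choose $U$ with $\Gamma\cap U=1$. Put $\tilde N=\Gamma\cap\tilde D$. By (NbC), a finite index subgroup $M$ of $\Gamma\cap(L\times U)$ centralizes $\tilde N$. So does the normal closure $C$ of $M$ in $\Gamma$. We claim that $\tilde N$ is finite. Since $C$ is infinite, this is immediate under (sIrr).

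Suppose instead that $G$ is compactly generated. The projection of $\Gamma\cap(L\times\tilde D)$ to $L$ is the standard lattice $\Lambda$ of \S\ref{sec:proof}, and $S$ is finite by Step 6. The projection of $M$ is a lattice commensurable with $\Delta$. By Lemma~\ref{lem:standard}(2), the group $C/(C\cap\tilde N)$ has finite index in $\Lambda$ and is finitely presented. In particular $C\tilde N$ has finite index in $\Gamma$.

Choose a finitely generated $C_0<C$ with $C_0\tilde N=C\tilde N$ that contains $\gamma M\gamma^{-1}$ for all $\gamma$ in a transversal of $C\tilde N$ in $\Gamma$. Since $\tilde N$ centralizes $C$, the group $C_0$ contains every conjugate of $M$. So $C=C_0$ is finitely generated. Its central subgroup $C\cap\tilde N$ has a finitely presented quotient, so it is finitely generated. It is normal in $\Gamma$, and therefore finite by (CZ). So $\Gamma$ is virtually isomorphic to $C\times\tilde N$, and the claim follows from (Irr).

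Now $\Radam(G)=\Radam(\tilde D)$. By Theorem~\ref{thm:known}(2), the open subgroup $\Radam(\tilde D)U$ of $\tilde D$ has a lattice contained in $\tilde N$. So $\Radam(G)$ is compact, and we may replace the embedding by its reduced pair. There $N$ is finite and normal, hence trivial. So all factors are split, and $G_2$ has the trivial group as a lattice. As $\Radam(G_2)=1$, we get $G_2=1$ and $G^\sharp=G$.

By Theorem~\ref{T:main}, $\Gamma<G$ is a building extension of a standard lattice. The groups $\Lambda\cap L_i$ are commuting infinite normal subgroups, and their product has finite index if $S$ is finite. So there is only one factor, by (sIrr) or by (Irr) respectively. This gives case (1) or (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:product}]
The envelope is compactly generated by \cite[Lemma 2.12]{CM}. We pass to the reduced pair and use the notation of \S\ref{sec:proof}. Let $D'<D^\sharp$ be the finite index subgroup that preserves each $X_\nu$. It contains $E$ and $Z$. Put $G'=L\times D'$ and $J=\calZ_{D'}(Z)$. Then $J$ is normal in $D'$, contains $H_{S'}$, and meets $Z$ trivially.

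Let $V<D'$ be the stabilizer of $o$. Since $V/Z$ is compact, $\Gamma_2$ is a lattice in $L''\times V$. It has trivial center, and it is finitely generated by Theorem~\ref{T:main}(4). Its centralizer $T$ in $L''\times V$ is therefore open in its normalizer. So $T\Gamma_2$ is closed, and $T\cong T\Gamma_2/\Gamma_2$ has finite Haar measure. Thus $T$ is compact, and so is $J\cap V\subset T$.

It follows that the injection
\[
D'\longrightarrow\prod_{\nu\in S'}\Aut(X_\nu)\times D'/J
\]
is proper. It maps $H_{S'}\times Z$ onto a cocompact subgroup. Take $G^{(0)}=L''\times D'/J$, and for each split factor take $L_i\times\prod_{\nu\in S_i}\Aut(X_\nu)$. The intersection of $\Gamma$ with $G^{(0)}$ is $\Gamma_2$, and the other intersections have finite index in the $\Lambda_i$. All assertions, except the one about (BT), now follow from Theorem~\ref{T:main}.

For that one, put $D_0=D'/J$. This group is compactly generated. Its amenable radical meets $Z$ trivially, so the preimage of the radical in $D'$ centralizes $Z$. Thus $\Radam(D_0)=1$.

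Consider any lattice $\Sigma<L_*\times D_0$ with (BT), where $L_*$ is semisimple, and let $U<D_0$ be compact open. The covolume of $\Sigma$ is the sum, over the double cosets $\Sigma dU$ in $D_0$, of the covolumes of $\Sigma\cap(L_*\times dUd^{-1})$ in $L_*\times dUd^{-1}$. These terms are bounded below, by (BT) and the Kazhdan--Margulis lower bound for covolumes of lattices in $L_*$ \cite[Chapter XI]{Rag}. So there are finitely many terms. Hence the closure of the projection of $\Sigma$ to $D_0$ is cocompact, and thus compactly generated. So $\Sigma$ is generated by $\Sigma\cap(L_*\times U)$ and finitely many elements, and it is finitely generated.

Suppose that $\Gamma_2$ projects discretely to a factor $L_i$ of $L''$. The kernel $\Sigma\supset N$ of this projection is a lattice as above, so it is finitely generated. The group $\Gamma_2\cap(L_i\times U)$ acts on $\Sigma$ by conjugation through the compact group $U$, hence with finite orbits. So a finite index subgroup of it centralizes $\Sigma$. Then $L_i$ is split, a contradiction. Thus all factors are $S$-arithmetic.

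Finally, take $\Sigma=\Gamma_2$. The normalizer of the discrete group $N$ is cocompact in $D_0$. So all conjugates of a small enough $U$ meet $N$ trivially. A Cayley--Abels graph on $D_0/U$ exhibits $\Gamma_2<G^{(0)}$ as a graph cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:adelic}]
Let $\Lambda<L\times Q$ be the natural embedding. The group $\Lambda$ is linear over a number field and has trivial amenable radical. So it has (BT), (CAF) and (NbC), as in Example~\ref{ex:fibre}. Non-trivial normal subgroups of its finite index subgroups are Zariski dense in $\bfH$, so it has (sIrr). After replacing $\Lambda$ by a finite index subgroup, we may assume that the given embedding $\Lambda<G$ is of one of the three types in Theorem~\ref{T:tri}.

Let $\Delta<\Lambda$ be the preimage of a compact open subgroup of $Q$. We use two observations.
\begin{itemize}
\item[(i)] A finitely generated subgroup of $\Lambda$ that contains $\Delta$ with infinite index is $S_1$-arithmetic for a finite set $S_1$. In particular $\Lambda$ is not finitely generated, which excludes type (1).
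\item[(ii)] Let $\alpha$ be a homomorphism from a subgroup of $\Lambda$ to $L$ that restricts to the inclusion on a finite index subgroup of $\Delta$. Then $\alpha$ is the inclusion. Indeed, $\lambda^{-1}\alpha(\lambda)$ centralizes a finite index subgroup of $\Delta$, so it is trivial by Borel density.
\end{itemize}

\emph{Type (2).} Here $G$ is a building extension of a second arithmetic embedding $\Lambda<\tilde L\times\tilde Q$, with corresponding subgroup $\tilde\Delta$. Choose a finitely generated subgroup that contains $\Delta$ and $\tilde\Delta$ with infinite index. By (i) it is an irreducible $S$-arithmetic lattice in two ways, with finite sets of places. By Margulis' strong rigidity \cite[Theorem VII.7.1]{Mar}, these two embeddings agree, on a finite index subgroup, up to a virtual isomorphism of the ambient groups. So $\Delta$ and $\tilde\Delta$ are commensurable. Moreover, some isomorphism $\tilde L\to L$ intertwines the embeddings on a finite index subgroup of $\Delta$. By (ii) it intertwines them on $\Lambda$.

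Lemma~\ref{lem:completion} gives a compatible isomorphism $\tilde Q\to Q$. It matches the minimal closed normal subgroups, which are the $H_\nu$. It also matches almost all the $U_\nu$, because a compact open subgroup meets $H_\nu$ in $U_\nu$ for almost all $\nu$. By Lemma~\ref{lem:building}(3), it comes from an isomorphism of the restricted products of buildings. So $G$ is a building extension of the natural embedding.

\emph{Type (3).} Here $\Lambda$ is uniform in a tdlc group $G$ with $\Radam(G)=1$. Write $G$ as an increasing union of compactly generated open subgroups $O_j$, where $\Lambda_j=\Lambda\cap O_j$ contains $\Delta$ with infinite index. Each $\Lambda_j$ is uniform in $O_j$, so it is finitely generated, and (i) applies. By \cite[Theorem B]{BFS}, every embedding of $\Lambda_j$ as a lattice in a tdlc group is trivial. So $W_j=\Radam(O_j)$ is open. It is compact by (CAF), and $\Lambda_j$ embeds with finite index in $O_j/W_j$.

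Let $i\le j$. The image of $W_i$ in $O_j/W_j$ is finite and normalized by $\Delta$. So each of its elements $w$ centralizes a finite index subgroup of $\Delta$. By (ii), $w$ centralizes the normal core of $\Lambda_j$ in $O_j/W_j$. By Lemma~\ref{lem:aut} it is central, so $w=1$. Thus $W_i\subset W_j$. The union of the $W_j$ is an open amenable normal subgroup of $G$, so it is trivial. Hence $G$ is discrete, and the embedding is trivial.
\end{proof}

\end{document}
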